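\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,hyperref}

\newtheorem{TEO}{Theorem}[section]
\newtheorem{LEM}[TEO]{Lemma}
\newtheorem{COR}[TEO]{Corollary}
\newtheorem{CLA}[TEO]{Claim}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand\Co{\mathbb C}
\newcommand\Qb{\overline{\mathbb Q}}
\newcommand\Oo{\mathcal O}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ks}{ks}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{A sharp inequality of Vojta type for powers of a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\setlength{\parskip}{.1 in}

\begin{abstract}
Let $(Y,D)$ be a complex curve of genus $g$ with $n$ marked points and $\chi=2g-2+n>0$, whose field of moduli has transcendence degree $3g-3+n-c$. We show that distinct nonconstant maps $f_1,\ldots,f_N\colon C\to Y$ from a curve $C$ satisfy
$$2g(C)-2+\#\textstyle\bigcup_i f_i^{-1}(D)\geq(\chi-c-N+1)\sum_i\deg f_i .$$
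Equality occurs for every $N$. For very general $(Y,D)$ and $N\leq\chi$, this gives the inequality of Vojta's general $abc$ conjecture over function fields on $Y^N$, for points of all degrees, with constant $\chi/(\chi-N+1)$. The Riemann--Hurwitz formula gives the constant $N$, and the conjectured constant is $1+\varepsilon$.
\end{abstract}

\maketitle

\section{Introduction and Results}

Let $X$ be a smooth complex projective variety and $\Delta$ a simple normal crossing divisor with $K_X+\Delta$ ample. We call \emph{Vojta constant} of $(X,\Delta)$, and write $v(X,\Delta)$, the infimum of the numbers $A>0$ such that
\begin{equation}\label{vojta}
\deg f^*(K_X+\Delta)\leq A\,\bigl(2g(C)-2+\#f^{-1}(\Delta)\bigr)
\end{equation}
for all nonconstant maps $f\colon C\to X$ from smooth projective curves, except those whose image lies in a proper closed subset depending on $A$. Points of $f^{-1}(\Delta)$ are counted without multiplicity. The function field analogue of Vojta's general $abc$ conjecture (\cite{V2}) predicts \eqref{vojta} for every $A>1$, up to an additive constant, when the gonality of $C$ is bounded. One would like to know how close to $1$ the constant can be taken, and whether the bound on the gonality is needed.

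If $X$ is a curve, then $v(X,\Delta)=1$ by the Riemann--Hurwitz formula. The much harder case of non-constant families of curves was treated by Vojta with the constant $2+\varepsilon$ in \cite{V1}, and by McQuillan and Yamanoi with the constant $1+\varepsilon$ (see \cite{Y}, \cite{Ga}). In higher dimension, inequalities of this kind have been obtained for varieties related to algebraic tori and abelian varieties (\cite{CZ}, \cite{GNSW}, \cite{Go}). For very general hypersurfaces and their complements they come from the variational method of Clemens, Ein and Voisin (\cite{C1}, \cite{E}, \cite{Vo}, \cite{Ch}, \cite{PR}). In the opposite direction, Autissier, Chambert-Loir and Gasbarri (\cite{ACG}) used Shimura varieties to show that, for curves of unbounded gonality, the constant cannot in general be smaller than $\dim X$.

The question is already open for the simplest varieties of log general type. Let $Y$ be a smooth projective curve of genus $g$ and $D\subset Y$ a set of $n$ points, with
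$$\chi:=2g-2+n>0,$$
and let $D_N=\sum_i\mathrm{pr}_i^*D$ on $Y^N$.

\begin{remark}\label{trivial}
A map $f\colon C\to Y^N$ is a tuple of maps $f_i\colon C\to Y$, and the left side of \eqref{vojta} is $\chi\sum\deg f_i$. The curves $Y\times\{\text{point}\}$, and the Riemann--Hurwitz formula for the $f_i$ of largest degree, show that
$$1\leq v(Y^N,D_N)\leq N.$$
The upper bound can be attained. Take $D=\emptyset$ and $Y=\Lambda\backslash\mathbb H$ with $\Lambda$ arithmetic. For $\gamma_1,\ldots,\gamma_N$ in the commensurator of $\Lambda$, the map $t\mapsto(\gamma_1t,\ldots,\gamma_Nt)$ descends to a compact curve which is \'etale over each factor of $Y^N$. The commensurator is dense in $\mathrm{PSL}_2(\mathbb R)$, so these curves are Zariski dense, and $v(Y^N,0)=N$. This is the phenomenon found in \cite{ACG}.
\end{remark}

Any improvement must therefore depend on the moduli of $(Y,D)$. Define the \emph{defect} $c=c(Y,D)$ as the codimension in $M_{g,n}$ of the smallest closed subvariety defined over $\Qb$ which contains the moduli point of $(Y,D)$. Thus the field of moduli has transcendence degree $3g-3+n-c$, and a very general pointed curve has defect $0$. In this note we show that, when $c$ and $N$ are small compared with $\chi$, the Riemann--Hurwitz bounds of the individual maps almost add up.

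\begin{TEO}\label{main}
Let $(Y,D)$ have defect $c$, and let $f_1,\ldots,f_N\colon C\to Y$ be pairwise distinct nonconstant morphisms from a smooth connected projective curve. Then
$$2g(C)-2+\#\bigcup_{i=1}^N f_i^{-1}(D)\;\geq\;(\chi-c-N+1)\sum_{i=1}^N\deg f_i .$$
\end{TEO}

\begin{COR}\label{const}
For every integer $m$ with $1\leq m\leq\min(N,\chi-c)$,
$$v(Y^N,D_N)\leq\frac Nm\cdot\frac{\chi}{\chi-c-m+1}.$$
In particular, let $\varepsilon>0$ and let $(Y,D)$ be very general with $\chi\geq(N-1)(1+1/\varepsilon)$. Then \eqref{vojta} holds on $(Y^N,D_N)$ with $A=1+\varepsilon$, for every curve contained neither in $D_N$ nor in a diagonal $\{x_i=x_j\}$.
\end{COR}

So in the very general case we get Vojta's inequality with an explicit exceptional set, no additive constant, and no bound on the gonality. We know of no earlier bound better than that of Remark \ref{trivial} for $g\geq2$. We stress that the corollary falls short of the full conjecture: for a fixed curve it gives $\varepsilon=(N-1)/(\chi-N+1)$, and not every $\varepsilon>0$. We do not know whether $v(Y^N,D_N)=1$ for very general $(Y,D)$.

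On the other hand, Theorem \ref{main} itself cannot be improved. This is best seen on the symmetric product $Y^{(N)}$. Let $x$ be the class of the divisor of cycles containing a given point, and let $\theta$ be the pull-back of the theta class under the Abel--Jacobi map.

\begin{TEO}\label{sym}
Let $Y$ have genus $g\geq2$ and defect $c$, and let $N\geq2$. Let $\Gamma\to Y^{(N)}$ be a map from a smooth connected projective curve, parametrizing divisors which have no common point and are generically reduced. Then
$$2g(\Gamma)-2\;\geq\;\theta\cdot\Gamma+(g-c-2N)\,x\cdot\Gamma .$$
Equality holds if and only if $\Gamma$ maps isomorphically onto a linear pencil and $c=g+2-2N$.
\end{TEO}

\begin{COR}\label{sharp}
Let $2\leq N\leq g/2+1$, let $Y$ be a very general $N$-gonal curve of genus $g$, and let $D=\emptyset$. Then equality holds in Theorem \ref{main} for the $N$ maps to $Y$ from the Galois closure of a degree $N$ map $Y\to\mathbb P^1$. This applies in particular to a very general curve of genus $2N-2$.
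\end{COR}

Thus any proof of the full conjecture would have to use an exceptional set larger than the union of the diagonals.

Theorem \ref{main} is the one-dimensional case of the following statement.

\begin{TEO}\label{higher}
Let $(Y,D)$ have defect $c$. Let $Z$ be a smooth connected projective variety of dimension $k$, and let $f=(f_1,\ldots,f_N)\colon Z\to Y^N$ be generically finite onto its image, with the $f_i$ nonconstant and pairwise distinct. Let $S\subset Z$ be a simple normal crossing divisor containing every $f_i^{-1}(D)$. Then there is an effective divisor $E$ of degree $c+N-k$ on $Y$ such that
$$H^0\Bigl(Z,\;K_Z+S-\sum_{i=1}^N f_i^*(K_Y+D-E)\Bigr)\neq0 .$$
\end{TEO}

We follow the variational method of \cite{C1}, \cite{E} and \cite{Vo}, in which deformations of the target produce meromorphic sections of the normal sheaf. Rational vector fields on $Y$, acting diagonally, span the tangent space of $Y^N$ away from the diagonals. However, a nonzero rational vector field vanishing on $D$ has at least $\chi$ poles, and this is too costly. If $Y$ is allowed to move, a single pole is enough: the corresponding deformation is a Schiffer variation. Schiffer variations were used in a similar spirit by Collino and Pirola (\cite{CP}) and by Clemens (\cite{C2}), and the determinant constructed below is a variant of the adjoint forms of \cite{CP}. We express deformations through derivations of the ground field, as is customary in the study of height inequalities over function fields (\cite{V1}, \cite{K}).

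Section 2 deduces all of these results from Claim \ref{claim}. Section 3 constructs the Schiffer variations and proves that claim.

\section{Proofs}

We first fix some terminology. Let $\Der(\Co)$ be the complex vector space of all derivations of the field $\Co$. Let $Z$ be a smooth connected variety with a simple normal crossing divisor $S$, and let $U\subset Z$ be a nonempty Zariski open set. A \emph{lift} of $\partial\in\Der(\Co)$ on $U$ is a derivation of the field $\Co(Z)$ which extends $\partial$ and, for each $z\in U$, preserves the ring $\Oo_{Z,z}$ and the ideal in it of each component of $S$. Two lifts of $\partial$ on $U$ differ by a section of $T_Z(-\log S)$.

Lifts exist locally. Indeed, near any point choose \'etale coordinates $t_1,\ldots,t_k$ such that each component of $S$ through the point is defined by one of the $t_j$. The unique extension of $\partial$ which kills all the $t_j$ preserves $\Co[t_1,\ldots,t_k]$. By \'etaleness it preserves the local rings, so it is a lift. It depends linearly on $\partial$.

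Put $T=T_Y(-D)$, and let $E$ be a reduced divisor on $Y$ disjoint from $D$. A \emph{lift of $\partial$ with poles on $E$} is a derivation of $\Co(Y)$ which, near every point of $Y$, is the sum of a lift of $\partial$ for the pair $(Y,D)$ and a section of $T(E)$.

\begin{proof}[Proof of Theorem \ref{higher}]
Since $S$ contains the sets $f_i^{-1}(D)$, the differential of $f$ is a map
$$df\colon T_Z(-\log S)\longrightarrow\bigoplus_{i=1}^Nf_i^*T .$$
Let $\eta$ be a lift of $\partial$ with poles on $E$, and let $\partial_Z$ be a lift of the same $\partial$ on an open set $U\subset Z$. Consider
$$\delta_i(\eta):=\partial_Z\circ f_i^*-f_i^*\circ\eta\;\colon\;\Co(Y)\longrightarrow\Co(Z).$$
This is a derivation along $f_i^*$ which vanishes on $\Co$, that is, a rational section of $f_i^*T_Y$. We contend that
\begin{equation}\label{reg}
\delta_i(\eta)\in H^0\bigl(U,f_i^*(T(E))\bigr).
\end{equation}
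The question is local, and adding a section of $T(E)$ to $\eta$ does not affect it. So we may assume that $\eta$ is a lift without poles. Then $\delta_i(\eta)$ takes regular functions to regular functions. If $u$ is a local equation of a point of $D$, then
$$\frac{\delta_i(\eta)(u)}{f_i^*u}=\frac{\partial_Z(f_i^*u)}{f_i^*u}-f_i^*\Bigl(\frac{\eta(u)}u\Bigr).$$
The second term is regular because $\eta$ preserves the ideal $(u)$. The first is regular because $f_i^*u$ is a unit times a monomial in the equations of the components of $S$. This proves \eqref{reg}.

Write $\delta(\eta)=(\delta_1(\eta),\ldots,\delta_N(\eta))$. Replacing $\partial_Z$ by another lift changes $\delta(\eta)$ by an element of the image of $df$.

Set $r=N-k$, and let $\eta_1,\ldots,\eta_r$ be lifts with poles on $E$ of arbitrary derivations of $\Co$. For a local frame $e_1,\ldots,e_k$ of $T_Z(-\log S)$, form the $N\times N$ determinant
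$$\det\bigl(df(e_1),\ldots,df(e_k),\delta(\eta_1),\ldots,\delta(\eta_r)\bigr).$$
It does not depend on the lifts chosen on $Z$, since changing them adds combinations of the first $k$ columns to the others. By \eqref{reg}, all entries of the $i$-th row are regular sections of $f_i^*(T(E))$. The local determinants therefore glue to a section
\begin{equation}\label{sigma}
\sigma(\eta_1,\ldots,\eta_r)\in H^0\Bigl(Z,\;K_Z+S-\sum_{i=1}^Nf_i^*(K_Y+D-E)\Bigr).
\end{equation}

It remains to make this section nonzero while keeping $E$ small. Choose $z\in Z\setminus S$ such that $df_z$ is injective and the points $x_i=f_i(z)$ are pairwise distinct. The normal space
$$\mathcal N_z=\Bigl(\bigoplus_{i=1}^NT_{Y,x_i}\Bigr)\Big/df(T_{Z,z})$$
has dimension $r$. If $E$ contains none of the $x_i$, let $\nu(\eta)\in\mathcal N_z$ be the class of the value of $\delta(\eta)$ at $z$. It is independent of $\partial_Z$ and linear in $\eta$.

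\begin{CLA}\label{claim}
There is a reduced divisor $E_0$ of degree $c$, disjoint from $D$ and from the $x_i$, with the following property. For every $y\in Y\setminus(D\cup E_0\cup\{x_1,\ldots,x_N\})$ one can choose a lift $\eta_y$, with poles on $E_0+y$, of some derivation of $\Co$, so that each hyperplane of $\mathcal N_z$ contains $\nu(\eta_y)$ for only finitely many $y$.
\end{CLA}

Granting the claim, we choose distinct points $y_1,\ldots,y_r$, one after the other, so that the vectors $\nu(\eta_{y_a})$ form a basis of $\mathcal N_z$. Take
$$E=E_0+y_1+\cdots+y_r .$$
This divisor has degree $c+N-k$, and $\sigma(\eta_{y_1},\ldots,\eta_{y_r})$ does not vanish at $z$.
\end{proof}

\begin{remark}\label{move}
Suppose that $r\geq1$, and keep $E_0,y_2,\ldots,y_r$ fixed. By the claim, the section \eqref{sigma} is nonzero for all but finitely many choices of $y_1$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
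Apply Theorem \ref{higher} with $Z=C$ and $S=\bigcup f_i^{-1}(D)$. The divisor $K_Y+D-E$ has degree $\chi-c-N+1$, and a line bundle on $C$ with a nonzero section has nonnegative degree.
\end{proof}

\begin{proof}[Proof of Corollary \ref{const}]
Let $f\colon C\to Y^N$ be nonconstant, with image contained neither in $D_N$ nor in a diagonal. Put $d=\sum\deg f_i$, constant maps having degree $0$, and put $e=2g(C)-2+\#f^{-1}(D_N)$.

If at least $m$ of the $f_i$ are nonconstant, we apply Theorem \ref{main} to $m$ of them of largest degree. Their degrees add up to at least $md/N$, so
$$e\geq(\chi-c-m+1)\,\frac mN\,d .$$
If fewer than $m$ are nonconstant, we apply the theorem to all the nonconstant ones and get the stronger inequality $e\geq(\chi-c-m+1)\,d$. Since $\deg f^*(K_{Y^N}+D_N)=\chi d$, the first assertion follows.

For the second, take $c=0$ and $m=N$. The hypothesis on $\chi$ gives $\chi\geq N$ and $\chi/(\chi-N+1)\leq1+\varepsilon$.
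\end{proof}

\begin{proof}[Proof of Theorem \ref{sym}]
Let $\gamma\colon\Gamma\to Y^{(N)}$ be the given map. The quotient map $\pi\colon Y^N\to Y^{(N)}$ is finite and flat of degree $N!$. Let $R=K_{Y^N}-\pi^*K_{Y^{(N)}}$ be its ramification divisor. The discriminant divisor of $\pi$ is $\pi_*R$, and $\pi^*\pi_*R=N!\,R$ because $R$ is invariant under permutations. We also recall the numerical equivalences
$$\pi^*x\equiv\sum_i\mathrm{pr}_i^*(\text{point}),\qquad K_{Y^{(N)}}\equiv\theta+(g-N-1)\,x$$
(see \cite{ACGH}, Chapter VII).

The fiber product $\Gamma\times_{Y^{(N)}}Y^N$ is flat and generically \'etale over $\Gamma$. Let $\widetilde C$ be its normalization, which may be disconnected, and let $f\colon\widetilde C\to Y^N$ be the induced map. The discriminant of the fiber product over $\Gamma$ is $\gamma^*\pi_*R$, whose degree equals $\deg f^*R$. Normalizing can only decrease the discriminant. Hence the Riemann--Hurwitz formula gives
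\begin{equation}\label{upper}
\deg K_{\widetilde C}\leq N!\,(2g(\Gamma)-2)+\deg f^*R .
\end{equation}
On each component of $\widetilde C$ the maps $f_i$ are nonconstant, since the divisors have no common point. They are pairwise distinct, since the general divisor is reduced. Summing Theorem \ref{main} over the components, we obtain
\begin{equation}\label{lower}
\deg K_{\widetilde C}\geq\deg f^*K_{Y^N}-(c+N-1)\,N!\;x\cdot\Gamma .
\end{equation}
Together, \eqref{upper} and \eqref{lower} yield
$$2g(\Gamma)-2\geq K_{Y^{(N)}}\cdot\Gamma-(c+N-1)\,x\cdot\Gamma=\theta\cdot\Gamma+(g-c-2N)\,x\cdot\Gamma .$$

A base point free pencil of degree $N$ satisfies the hypotheses of the theorem, and has $\theta\cdot\Gamma=0$ and $x\cdot\Gamma=1$. For such a pencil the inequality reads
\begin{equation}\label{pencil}
g-c-2N\leq-2 ,
\end{equation}
and it is an equality exactly when $c=g+2-2N$.

Conversely, suppose that equality holds for some $\Gamma$. Then it holds in \eqref{lower}, and hence in Theorem \ref{main} for each component $C$ of $\widetilde C$. The line bundle
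$$K_C-\sum_if_i^*(K_Y-E_0-y_1-\cdots-y_{N-1})$$
thus has degree $0$. By Remark \ref{move} it has a nonzero section, and so is trivial, for all but finitely many $y_1$. It follows that the morphism $Y\to\Pic(C)$, $y\mapsto\sum f_i^*y$, is constant. Therefore $\sum f_i^*$ vanishes on $\Pic^0(Y)$, and its dual $\sum f_{i*}$ vanishes on $\Pic^0(C)$. In other words, all the divisors parametrized by $\Gamma$ are linearly equivalent, and $\theta\cdot\Gamma=0$.

The complete linear system containing these divisors has no base point. It therefore contains a base point free pencil, so \eqref{pencil} holds. We conclude that
$$2g(\Gamma)-2=(g-c-2N)\,x\cdot\Gamma\leq-2\,x\cdot\Gamma .$$
Here $x\cdot\Gamma\geq1$ is the degree of $\Gamma$ in the linear system. This forces $g(\Gamma)=0$, $x\cdot\Gamma=1$ and $g-c-2N=-2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sharp}]
For $2\leq N\leq g/2+1$, the $N$-gonal locus in $M_g$ is irreducible of dimension $2g+2N-5$, by a classical theorem of Segre (see \cite{AC}). It is defined over $\mathbb Q$, so its very general member has defect $g+2-2N$. Equality then holds in Theorem \ref{sym} for the pencil of degree $N$. As we saw in the proof of that theorem, equality follows in Theorem \ref{main} for each component of $\widetilde C$. These components are copies of the Galois closure of the pencil.
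\end{proof}

\section{Schiffer Variations and Proof of Claim \ref{claim}}

The local lifts of $\partial\in\Der(\Co)$ to $(Y,D)$ form a torsor under $T$. Its class defines a linear map
$$\ks\colon\Der(\Co)\longrightarrow H^1(Y,T).$$
Since $\chi>0$, we have $H^0(Y,T)=0$ and $h^1(Y,T)=3g-3+n$. The defect enters the argument through the following standard fact, whose proof we recall.

\begin{LEM}\label{rank}
The image of $\ks$ has codimension $c$.
\end{LEM}

\begin{proof}
Choose a smooth affine variety $B$ over $\Qb$, \'etale over the moduli stack of pointed curves, and a point $b\in B(\Co)$ at which the fiber of the induced family $(\mathcal Y,\mathcal D)\to B$ is $(Y,D)$. The classical Kodaira--Spencer map $T_{B_\Co,b}\to H^1(Y,T)$ is an isomorphism.

Regard $b$ as a homomorphism $\Oo(B)\to\Co$, and let $F$ be the fraction field of its image. Then $F$ has transcendence degree $3g-3+n-c$. Each $\partial\in\Der(\Co)$ kills $\Qb$, so $\partial\circ b$ is a tangent vector at $b$. Every derivation $F\to\Co$ extends to $\Co$. Hence the vectors $\partial\circ b$ form a subspace of dimension $3g-3+n-c$.

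It suffices to identify $\ks(\partial)$ with the Kodaira--Spencer class of $\partial\circ b$. Extend this vector to a vector field $\xi$ on $B_\Co$. On the members of an affine cover of $\mathcal Y_\Co$, lift $\xi$ to vector fields $\xi_\alpha$ tangent to $\mathcal D_\Co$. Let $\partial$ act on $\mathcal Y_\Co=\mathcal Y\otimes_{\Qb}\Co$ through the second factor. The ideal of the fiber over $b$ is generated by the elements $u\otimes1-1\otimes b(u)$ with $u\in\Oo(B)$. The derivation $\xi_\alpha+\partial$ sends such an element to the function $\xi(u)-\partial(b(u))$ on $B_\Co$, which vanishes at $b$. So the derivations $\xi_\alpha+\partial$ restrict to local lifts of $\partial$ on $(Y,D)$. Their differences are the restrictions of the $\xi_\alpha-\xi_\beta$, which form the Kodaira--Spencer cocycle.
\end{proof}

Fix a subspace $W\subset\Der(\Co)$ which maps isomorphically onto the image of $\ks$. For a reduced divisor $E$ disjoint from $D$, let $\Theta(E)$ be the vector space of all lifts with poles on $E$ of elements of $W$. The lifts of $0$ are the sections of $T(E)$. The obstruction to lifting $\partial$ with poles on $E$ is the image of $\ks(\partial)$ in $H^1(Y,T(E))$. We thus have an exact sequence
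\begin{equation}\label{seq}
0\longrightarrow H^0(Y,T(E))\longrightarrow\Theta(E)\longrightarrow W\longrightarrow H^1(Y,T(E)).
\end{equation}

\begin{LEM}\label{basis}
There is a reduced divisor $E_0$ of degree $c$, disjoint from $D$ and from any prescribed finite set, such that:
\begin{enumerate}
\item for each $y\notin D\cup E_0$, the space $\Theta(E_0+y)$ is one-dimensional;
\item if $\eta_y$ denotes a generator of this space, and $y_1,\ldots,y_m$ are distinct points outside $D\cup E_0$, then $\eta_{y_1},\ldots,\eta_{y_m}$ is a basis of $\Theta(E_0+y_1+\cdots+y_m)$.
\end{enumerate}
\end{LEM}

When $c=0$, the class in $H^1(Y,T)$ of the derivation lifted by $\eta_y$ is the usual Schiffer variation at $y$.

\begin{proof}
Let $Q\subset H^0(Y,2K_Y+D)$ be the annihilator of $\ks(W)$ under Serre duality. By Lemma \ref{rank} it has dimension $c$. The dual of $H^1(Y,T(E))$ is $H^0(Y,2K_Y+D-E)$. Hence the last map in \eqref{seq} is surjective if and only if no nonzero element of $Q$ vanishes on $E$. Let $E_0$ consist of $c$ general points, so that no nonzero element of $Q$ vanishes on $E_0$. For $E\geq E_0$, the sequence \eqref{seq} and the Riemann--Roch theorem give
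\begin{align*}
\dim\Theta(E)&=h^0(T(E))-h^1(T(E))+\dim W\\
&=\bigl(\deg E-(3g-3+n)\bigr)+(3g-3+n-c)=\deg E-c .
\end{align*}
This proves (1), and shows that $\Theta(E_0)=0$. In particular $\eta_y$ has an actual pole at $y$.

For $y\in E$, taking the polar part at $y$ defines a linear map $\Theta(E)\to T(y)|_y$. The polar part of $\eta_{y_a}$ at $y_b$ is nonzero exactly when $a=b$. So $\eta_{y_1},\ldots,\eta_{y_m}$ are linearly independent, and they lie in a space of dimension $m$.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim}]
Take $E_0$ and the $\eta_y$ as in Lemma \ref{basis}, with $E_0$ disjoint from the $x_i$. We must show that, for any infinite set $I\subset Y\setminus(D\cup E_0\cup\{x_1,\ldots,x_N\})$, the vectors $\nu(\eta_y)$ with $y\in I$ span $\mathcal N_z$.

Choose distinct points $y_1,\ldots,y_m\in I$ and put $E=E_0+y_1+\cdots+y_m$. For $m$ large we have $H^1(Y,T(E-x_1-\cdots-x_N))=0$. Since the $x_i$ are distinct and lie outside $D\cup E$, the evaluation map
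$$H^0(Y,T(E))\longrightarrow\bigoplus_{i=1}^NT_{Y,x_i}$$
is then surjective. A section $w\in H^0(Y,T(E))$ is a lift of the zero derivation, so we may compute $\nu(w)$ with $\partial_Z=0$. We find that $\nu(w)$ is the class of $-(w(x_1),\ldots,w(x_N))$. Therefore $\nu\colon\Theta(E)\to\mathcal N_z$ is surjective. By Lemma \ref{basis}, the space $\Theta(E)$ is spanned by $\eta_{y_1},\ldots,\eta_{y_m}$, and the claim follows.
\end{proof}

\end{document}
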